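# The sharp regularity of curvature blow-up sets of embedded minimal disks

Claude

*Autonomous unpublished manuscript*

**Abstract.** White proved that the curvatures of a sequence of embedded minimal disks in $\mathbb R^3$ blow up on a set that lies locally in a $C^1$ curve, and asked whether the curve can be taken to be $C^{1,1}$. We show that it cannot. The optimal modulus of continuity for its tangent is $t\log\log(1/t)$. We also show that every closed subset of a $C^{1,1}$ curve is locally a blow-up set.

## 1. Introduction

Let $D_n$ be minimal disks properly embedded in an open set $U\subset\mathbb R^3$. Their *blow-up set* $K$ consists of the points of $U$ that are limits of points $p_n\in D_n$ with $|A|(p_n)\to\infty$, where $A$ is the second fundamental form. After passing to a subsequence, the $D_n$ converge in $U\setminus K$ to a minimal lamination.

The best previous results on $K$ that I know are these.

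- It lies locally in a Lipschitz curve (Colding–Minicozzi [2]), and in fact in a $C^1$ curve (White [11]).
- If $K$ is itself a curve, then it is $C^{1,1}$ (Meeks [7]).
- Every $C^{1,1}$ curve occurs (Meeks–Weber [10]).
- Every closed subset of a straight line occurs (Hoffman–White [5] and Kleene [6], extending examples of Colding–Minicozzi, Dean and Khan).

White [11, Question 1] asked whether $C^1$ can be replaced by $C^{1,1}$ in general. He also asked whether every closed subset of a $C^{1,1}$ curve occurs [11, Question 2]; see also [5, Q2 and Q3]. Put
$$\omega(t)=t\log\log(1/t),\qquad 0<t\le 1/100 .$$

**Theorem A.** *Near each of its points, after a rotation, $K$ lies on the graph of a $C^1$ function $f:\mathbb R\to\mathbb R^2$ satisfying $|f'(s)-f'(t)|\le C\omega(|s-t|)$ for $|s-t|\le 1/100$. In particular, $K$ lies locally in a curve that is $C^{1,\alpha}$ for every $\alpha<1$.*

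**Theorem B.** *There are properly embedded minimal disks $D_n$ in a ball, and a point $p\in K$, with the following property. If $K$ lies near $p$ on the rotated graph of a $C^1$ function $f$, then the modulus of continuity of $f'$ is not $o(\omega)$. In particular, no $C^{1,1}$ curve contains $K$ near $p$.*

**Theorem C.** *Let $K$ be a closed subset of an embedded $C^{1,1}$ curve, and let $p\in K$. For every sufficiently small $r$, there are properly embedded minimal disks in $B_r(p)$ whose curvatures blow up at every point of $K\cap B_r(p)$ and are locally bounded elsewhere.*

**Method.** Hoffman and McCuan [4] perturb the Weierstrass data of the helicoid holomorphically, keeping a reality condition along the axis. They prove embeddedness by integrating the deviation from the helicoid along curves that run out from the axis. Section 2 proves a criterion, involving a similar integral, for a bent axis with variable pitch, and Theorems B and C follow from it. I borrow the use of Björling data from [10], and the idea of foliating by rotated half-surfaces from [5].

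For Theorem A, I use a minimal foliation fitted to the disk. A first-variation identity then bounds the sideways drift of the axis by a Dirichlet energy.

The letters $C,c$ denote positive constants, which are absolute unless stated otherwise.

## 2. An embeddedness criterion

The dot product on $\mathbb C^3$ is bilinear. Write $w=x+iy$, $v=\frac12(1,i,0)$, and
$$\mathbf n(w)=(\cos w,\sin w,0)=e^{-iw}v+e^{iw}\bar v .$$
Let $I=[x_-,x_+]$ contain $0$, let $L:I\to(0,\infty)$ be continuous, and put $\Omega=\{x\in I,\ |y|\le L(x)\}$. Let $\varepsilon$ be a scalar function and $R$ an $SO(3,\mathbb C)$-valued function, both holomorphic near $\Omega$ and real on $I$. Define
$$X^\phi(w)=\operatorname{Re}\int_0^w\varepsilon(z)R(z)\big(e_3-i\mathbf n(z+\phi)\big)\,dz .$$
The integrand is a nonzero null vector, so each $X^\phi$ is a minimal immersion. All of them contain the *core curve*
$$\mathbf c(x)=\int_0^x\varepsilon Re_3 .$$
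When $R=\mathrm{Id}$, the Weierstrass data are $dg/g=i\,dw$ and $dh=\varepsilon\,dw$. Put $\kappa=\operatorname{Re}\varepsilon/|\varepsilon|$ and $h(x)=\int_0^x\varepsilon$.

**Proposition 1.** *There is $\eta>0$ with the following property. Suppose that, for $x\in I$ and $0\le y\le L=L(x)$,*

- **(H1)** $\operatorname{Re}\varepsilon>0$ *and* $|\varepsilon'|\le\eta\operatorname{Re}\varepsilon$;
- **(H2)** $|R-\mathrm{Id}|\le\eta$, $\ |R'|\le\eta\kappa e^{-L/2}$, *and* $|R'v|\le\eta\kappa e^{-(L+y)/2}$;
- **(H3)** $\varepsilon(x)\le\eta^2$, $\ |\varepsilon(x+iL)|e^L\ge1$, *and* $h(x_\pm)=\pm1$.

*Then $X^0(\Omega)$ contains a minimal disk $D$ that is properly embedded in $B_{1/4}$ and contains $\mathbf c(I)\cap B_{1/4}$. At $\mathbf c(x)$ we have $|A|\ge1/(2\varepsilon(x))$. Conversely, a point of $D$ with $|A|\ge M$ lies within $C/M$ of some $\mathbf c(x)$ with $\varepsilon(x)\le C/M$.*

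**Proof.** Fix $w$ with $y>0$, and write $z=x+is$ for $0\le s\le y$. By (H1), the values of $\operatorname{Re}\varepsilon$ at $z$ and at $w$ differ by a factor at most $e^{\eta(y-s)}$. The same holds for $|\varepsilon|$.

*Step 1: $\partial_\phi X^\phi$ is transverse to the surface.* Let $\nu$ be the unit normal at $w$. Integration by parts gives
$$\partial_xX^\phi-\partial_\phi X^\phi=\operatorname{Re}(\varepsilon Re_3)(w)+\operatorname{Re}\int_0^y(\varepsilon R)'(z)\,\mathbf n(z+\phi)\,ds. \tag{1}$$
By (H2),
$$\beta:=\int_0^y|R'|\,ds\le C\eta\,\kappa(w)\,e^{-y/4}\tanh y .$$
The helicoid $\varepsilon=1$, $R=\mathrm{Id}$ has normal $\nu_0=(\tanh y)e_3-(\operatorname{sech}y)\,\mathbf n'(x+\phi)$. The tangent plane does not depend on $\varepsilon$, so $|\nu-R(x)\nu_0|\le C\beta$ for the appropriate sign of $\nu$. Hence
$$\nu\cdot\operatorname{Re}(\varepsilon Re_3)(w)=(1+O(\eta))\operatorname{Re}\varepsilon(w)\tanh y,\qquad |\nu\cdot R(z)\bar v|\le Ce^{-y/4}.$$

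Since $\nu\cdot R(w)(e_3-i\mathbf n(w+\phi))=0$, we have $|\nu\cdot R(w)v|\le Ce^{-y}$. Integrating the bound on $R'v$ gives $|\nu\cdot R(z)v|\le Ce^{-(y+s)/2}$. Thus
$$|\nu\cdot R(z)\mathbf n(z+\phi)|\le Ce^{(s-y)/4}.$$
Also $|\varepsilon(z)R'(z)\mathbf n(z+\phi)|\le2\eta\operatorname{Re}\varepsilon(z)\,e^{(s-y)/2}$. Using (H1), the normal component of the integral in (1) is therefore at most $C\eta\operatorname{Re}\varepsilon(w)\tanh y$. For small $\eta$ we conclude that
$$-\nu\cdot\partial_\phi X^\phi=(1+O(\eta))\operatorname{Re}\varepsilon(w)\tanh y>0. \tag{2}$$

*Step 2: the boundary avoids the ball.* The vector $V=\operatorname{Re}\big(\varepsilon(w)e^{-i(w+\phi)}v\big)$ is horizontal, and
$$|V|=\tfrac12|\varepsilon(w)|e^y\ge\tfrac12\varepsilon(x)e^{(1-\eta)y}.$$
We have
$$X^\phi(w)-\mathbf c(x)=\operatorname{Re}\int_0^y\varepsilon R\,\big(ie_3+\mathbf n(z+\phi)\big)ds=V+O(\eta|V|)+O\big(\varepsilon(x)(1+y)e^{\eta y}\big).$$
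The last error is $O(\sqrt{\varepsilon(x)|V|})$. Hence $|X^\phi(w)-\mathbf c(x)|\le C|V|$, and
$$X^\phi(w)=h(x)e_3+V+O(\eta)(1+|V|).$$
By (H3), $|X^\phi(w)|>1/4$ whenever $y=L(x)$ or $x=x_\pm$.

*Step 3: injectivity.* On the solid tube $\{(x,\zeta)\in I\times\mathbb C:|\zeta|\le L(x)\}$, define
$$\Psi(x,ye^{i\phi})=X^\phi(x+iy).$$
We can write $X^\phi=\operatorname{Re}\mathbf c(w)+\cos\phi\operatorname{Im}m_1(w)+\sin\phi\operatorname{Im}m_2(w)$, where $\mathbf c,m_1,m_2$ are holomorphic and real on $I$. The first term is even in $y$ and the others are odd. So the definition of $\Psi$ is consistent for both signs of $y$, and $\Psi$ is smooth across $\zeta=0$.

At $\zeta=0$, the differential of $\Psi$ has columns $\varepsilon Re_3,\varepsilon Re_1,\varepsilon Re_2$. Together with (2), this shows that $\Psi$ is a local diffeomorphism. By Step 2, the component of $\Psi^{-1}(B_{1/4})$ containing the origin maps properly to $B_{1/4}$. That map is a covering of a ball, hence a diffeomorphism.

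Consequently, $X^0$ properly embeds the component of $(X^0)^{-1}(B_{1/4})$ containing $0$. This component is simply connected because $|X^0|^2$ is subharmonic. Its image $D$ contains $\mathbf c(I)\cap B_{1/4}$, because $|\mathbf c(x)|$ increases as $x$ moves away from $0$.

*Step 4: curvature.* Along the core, $|\partial_x\nu|\ge1-\eta$ and $|\mathbf c'|=\varepsilon$. This gives the lower bound. In general, $|R'|\le\eta$ implies that the Gauss map has bounded derivative in $w$. The conformal factor is comparable to $|V|$, so $|A|\le C/|V|$. The last assertion now follows from Step 2. Points with $y<0$ are covered by the identity $X^0(\bar w)=X^\pi(w)$. ∎

## 3. Proof of Theorem B

### One block

For large $a$, set
$$\sigma=a^{3/4},\quad \ell=a-\sigma,\quad d=30\sigma e^{-\ell},\quad \tau(x)=1+\frac{x^2}{\sigma^2},\quad L(x)=\ell+\log\tau(x),$$
$$P(w)=\frac d\pi\,\frac a{a^2+w^2},\qquad G(w)=e^{-\ell}\exp\Big(-\frac{(w-i\ell)^2}{\sigma^2}\Big).$$
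The function $P$ will be the pitch, and $G$ the rate of bending. Note that $\int_{\mathbb R}P=d$ and $\log a\sim\log\log(1/d)$.

**Lemma 2.** *For large $a$, the following hold on $\{|y|\le L(x)\}$.*

1. $|P'|\le(8/\sigma)\operatorname{Re}P$ *and* $\operatorname{Re}P\ge|P|/(4\tau)$. *Moreover, $\operatorname{Re}P/|P|\to1$ as $|x|\to\infty$.*
2. $\operatorname{Re}P(x+iL)\ge e^{-L}$.
3. $|G|\le C\tau^{-2}e^{-0.9L}$. *If $y\ge0$, then also* $|G|\le C\tau^{-2}e^{-(L+y)/2}$.
4. $\displaystyle\Big|\int_{\mathbb R}P(x)\int_{-\infty}^xG(t)\,dt\,dx\Big|\ge c\,d^2\log a$.

**Proof.** Let $Z=a^2+w^2$. If $\log\tau\le\sigma/2$, then $|y|\le a-\sigma/2$. Otherwise $|y|\le|x|/2$. In both cases,
$$\operatorname{Re}Z\ge\tfrac12(a\sigma+x^2),\qquad y^2\le a^2+\tfrac14x^2,\qquad\text{and hence}\qquad \frac{(\operatorname{Im}Z)^2}{\operatorname{Re}Z}\le\frac{8ax^2}\sigma .$$
Therefore $|P'|/\operatorname{Re}P=2|w|/\operatorname{Re}Z\le8/\sigma$ and $|Z|^2\le16\tau(\operatorname{Re}Z)^2$. Since $L(x)=o(|x|)$, this proves part 1.

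At $y=L$ we have $\operatorname{Re}Z\le2a\sigma+x^2$, so $|Z|^2/\operatorname{Re}Z\le9a\sigma\tau$. Thus $\operatorname{Re}P\ge d/(9\pi\sigma\tau)\ge e^{-L}$, which is part 2.

For part 3, write
$$|G|=\exp\big(-\ell+1-\tau+(y-\ell)^2/\sigma^2\big).$$
The term $(y-\ell)^2/\sigma^2$ is always at most $8\sqrt a+\tau/2$. It is at most $(\ell-y)/2$ for $0\le y\le\ell$, and at most $\tau/2$ for $\ell\le y\le L$. The remaining factor $e^{-\tau/2}$ absorbs all powers of $\tau$.

The integral in part 4 equals $\int_{\mathbb R}GH$, where $H(w)=\frac d2-\frac d\pi\arctan(w/a)$. The function $H$ is bounded and holomorphic for $0\le y\le\ell$. Shifting the contour gives
$$\int_{\mathbb R}GH=e^{-\ell}\int_{\mathbb R}e^{-x^2/\sigma^2}H(x+i\ell)\,dx .$$
Here
$$-\operatorname{Im}H(x+i\ell)=\frac d{4\pi}\log\frac{x^2+(a+\ell)^2}{x^2+\sigma^2}.$$
This is positive everywhere, and is at least $c\,d\log a$ for $|x|\le\sigma$. Part 4 follows. ∎

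### Assembling the blocks

Let $\eta$ be as in Proposition 1. Take $a_j=a_0+j$ with $a_0$ large, and attach the subscript $j$ to the objects above. We may assume that $\sum d_j^{0.8}<\eta^2/2$ and $8/\sigma_j\le\eta$. By Lemma 2(3), we may also assume that $\int_{\mathbb R}|G_j|\le d_j^{0.8}$.

Put $s_j=d_1+\dots+d_j$. For integers $J,n$ and a small absolute constant $\delta>0$, define
$$\varepsilon(w)=\frac1n+\sum_{j\le J}P_j(w-ns_j),\qquad b(w)=\delta\sum_{j\le J}G_j(w-ns_j),\qquad L(x)=\min_{j\le J}L_j(x-ns_j).$$
Let $b^*(w)=\overline{b(\bar w)}$, and define $R$ by
$$R'\xi=R\big((b\bar v+b^*v)\times\xi\big)\quad(\xi\in\mathbb C^3),\qquad R(0)=\mathrm{Id}. \tag{3}$$
Then $R$ is entire, takes values in $SO(3,\mathbb C)$, and is real on $\mathbb R$. The important feature is that $R'v=b\,R(\bar v\times v)$ does not involve $b^*$. Choose $I$ so that $h(x_\pm)=\pm1$.

Fix $J$ and let $n$ be large. Conditions (H1) and (H3) follow from Lemma 2(1),(2), since all the summands of $\varepsilon$ have positive real part on $\Omega$.

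To check (H2), abbreviate $\tau_j=\tau_j(x-ns_j)$. Then $\sum_j\tau_j^{-1}\le2$. The $k$th summand satisfies $\operatorname{Re}P_k\ge|P_k|/2$ unless $x$ lies within an $n$-independent distance of $ns_k$. In that case $\tau_k\le\tau_j$ for all $j$. By Lemma 2(1), it follows that $\kappa\ge1/(4\tau_j)$ for every $j$. Lemma 2(3) now gives, for $0\le y\le L$,
$$|b|+|b^*|\le C\delta\kappa e^{-0.9L},\qquad |b|\le C\delta\kappa e^{-(L+y)/2}.$$
Integrating (3) along $\mathbb R$ and then vertically gives $|R-\mathrm{Id}|\le C\delta$. So (H2) holds for small $\delta$, and Proposition 1 produces disks $D_{J,n}$.

### The blow-up set

As $n\to\infty$, we have $\varepsilon(ns_j\pm\sqrt n)\to0$. On the interval $[ns_{j-1}+\sqrt n,\ ns_j-\sqrt n]$, we have $\int\varepsilon\to d_j$ and $\int|b|\to0$. It follows that $\mathbf c(ns_j-\sqrt n)\to p_j$ and $\mathbf c(ns_j+\sqrt n)\to q_j$, where $q_0=0$ and
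$$p_j-q_{j-1}=d_jR_je_3,\qquad q_j-p_j=R_j\int_{\mathbb R}P_jQ_je_3\,dx .$$
Here $Q_j$ solves the differential equation (3) on $\mathbb R$ with $b=\delta G_j$ and $Q_j(-\infty)=\mathrm{Id}$. The rotations $R_j$ are given by $R_1=\mathrm{Id}$ and $R_{j+1}=R_jQ_j(+\infty)$.

These points do not depend on $J$. A diagonal sequence $D_{J,n(J)}$ therefore blows up at every $p_j$ and $q_j$, and at their common limit $p\in B_{1/4}$.

Identify the horizontal plane with $\mathbb C$. On the real axis, $(b\bar v+b^*v)\times e_3=-ib$. Thus
$$Q_j(x)e_3=e_3-i\delta\int_{-\infty}^xG_j+O(d_j^{1.6}).$$
By Lemma 2(4), the component of $q_j-p_j$ perpendicular to $R_je_3$ has length at least $c\,d_j^2\log a_j$ for large $j$. The chords $q_{j-1}p_j$ and $p_jq_j$ have length at most $d_j$. So the lines containing them meet at an angle of at least $c\,\omega(d_j)$.

If these three points lie on a rotated graph of $f$, the slopes of the two chords are averages of $f'$. The angle is then at most $2\sup_{|s-t|\le d_j}|f'(s)-f'(t)|$. This proves Theorem B. ∎

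## 4. Proof of Theorem C

Fix a small $\delta>0$ and dilate $B_r(p)$ to $B_{1/4}$. For small $r$, after a rigid motion, $K$ agrees in this ball with $\{(f(t),t):t\in E\}$. Here $f:\mathbb R\to\mathbb R^2$ satisfies $f(0)=f'(0)=0$ and $|f''|\le\delta$, and $E$ is a closed set containing $0$ and $\{|t|\ge1\}$.

On each component $(\alpha,\beta)$ of $\mathbb R\setminus E$, replace $f$ by the cubic with the same endpoint values and derivatives. Then $|f''|\le C\delta$. Put $\rho(t)=(t-\alpha)(\beta-t)/(\beta-\alpha)$ on that component, and $\rho=0$ on $E$. Both $f''$ and $\rho'$ are bounded, and both are affine on each component of $\mathbb R\setminus E$.

With $g_n(z)=n\pi^{-1/2}e^{-n^2z^2}$, define the entire functions
$$f_n=f*g_n,\qquad\rho_n=\rho*g_n+1/n .$$
For real $t$ we have $1/n\le\rho_n(t)\le\operatorname{dist}(t,E)+2/n\le3$. We claim that
$$|\rho_n'(z)|\le C\quad\text{and}\quad|f_n''(z)|\le C\delta\qquad\text{for }|z-t|\le\rho_n(t)/4. \tag{4}$$

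Let $k$ be $\rho'$ or $f''$, and write $z=t'+is$. If $|s|\le2/n$, then $|k*g_n(z)|\le e^4\|k\|_\infty$. Otherwise $\Delta:=\operatorname{dist}(t',E)\ge2|s|$, and $k$ agrees with an affine function $k_0$ on $(t'-\Delta,t'+\Delta)$. We have $k_0*g_n=k_0$ and $|k_0(z)|\le C\|k\|_\infty$. Since $1/\Delta\le n$, we also have
$$|(k-k_0)*g_n(z)|\le C\|k\|_\infty\int_{|u|>\Delta}\frac{|u|}\Delta\,ne^{-3n^2u^2/4}\,du\le C\|k\|_\infty .$$
This proves (4).

Now solve $z'(w)=\delta\rho_n(z(w))^2$ with $z(0)=0$. For real $x$, put $t=z(x)$. By (4), $|\rho_n(z)/\rho_n(t)-1|\le1/10$ on a disk $|z-t|\le c\rho_n(t)$. So the solution extends to $|w-x|\le c/(2\delta\rho_n(t))$, with values in that disk. For small $\delta$, this radius exceeds
$$L(x):=\log\frac2{\delta\rho_n(t)^2}.$$

For small $\xi\in\mathbb R^2$, let $\mathcal R(\xi)$ be the rotation about a horizontal axis taking $e_3$ to $(\xi,1)/\sqrt{1+\xi\cdot\xi}$. It extends holomorphically near $\xi=0$. Set
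$$\varepsilon=z'\sqrt{1+f_n'(z)\cdot f_n'(z)},\qquad R=\mathcal R(f_n'(z)),$$
and choose $I$ so that $h(x_\pm)=\pm1$. On $\Omega$ we then have
$$\kappa\ge\tfrac12,\qquad|\varepsilon|e^L\ge1,\qquad|\varepsilon|+|\varepsilon'/\varepsilon|+|R-\mathrm{Id}|\le C\delta,\qquad|R'|\le C\delta e^{-L}.$$
So Proposition 1 applies. The core curves $(f_n(t)-f_n(0),t)$ converge to the graph of $f$. Along them, $\varepsilon$ converges uniformly to $\delta\rho^2\sqrt{1+|f'|^2}$, which vanishes exactly on $E$. The curvature statements of Proposition 1 complete the proof. ∎

## 5. The structure of a disk near a point of large curvature

From now on, "disk" means a compact embedded minimal disk. We write $x=(x',x_3)\in\mathbb C\times\mathbb R$, and $\nu$ is the unit normal. We use three known results.

**(F1)** Let $0\in D_n$, $|A|(0)\ge1$ and $\operatorname{dist}(0,\partial D_n)\to\infty$. Then a subsequence does one of two things.

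- It converges smoothly to a helicoid.
- It converges to a foliation by parallel planes, away from the perpendicular line through $0$. The curvatures blow up at every point of that line. Off the line, they are locally bounded and the tangent planes converge.

This combines [2, Theorem 0.1], [8] and [7]; see also [9, Theorem 1.1]. Convergence to the helicoid has multiplicity one, since two sheets would yield a positive Jacobi field and the helicoid is unstable.

**(F2)** [1, Theorem 0.2] For each $\delta>0$ there is $C_\delta$ with the following property. Suppose $0\in D$, $|A|(0)\ge1/\rho$ and $\partial D\cap B_s=\emptyset$. Then $D$ contains a two-valued graph over the annulus $C_\delta\rho<r<s/C_\delta$ in some plane through $0$, with gradient at most $\delta$ and height at most $\delta r$.

**(F3)** [2, Corollary 0.4] If two disjoint disks with boundaries in $\partial B_s$ both meet $B_{cs}$, then both satisfy $|A|\le C/s$ in $B_{cs}$.

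**Lemma 3.** *Suppose the curvatures of disks $D_n$ blow up at $p$, and their boundaries stay away from $p$. Then, along a subsequence, there are $p_n\in D_n$ with $p_n\to p$, $|A|(p_n)\to\infty$ and $\nu_3(p_n)=0$.*

**Proof.** Take $y_n\to p$ with $s_n=|A|(y_n)^{-1/2}\to0$. Maximize $|A|\operatorname{dist}(\cdot,\partial B_{s_n}(y_n))$ in that ball, and dilate about the maximum point by the curvature there. The dilated disks have locally bounded curvature, so they subconverge to a helicoid. On any helicoid, $\nu_3$ changes sign and $|A|>0$. ∎

Let $\mathcal Z=\{|x'|\le1,\ |x_3|\le2\}$.

**Proposition 4.** *For each small $\eta>0$ there is $\Lambda$ with the following property. Let $D$ be a disk with $\partial D\cap B_\Lambda=\emptyset$ and with $|A|\ge\Lambda$ somewhere in $B_{1/\Lambda}$. After an orthogonal transformation, the following hold.*

**(a)** *The set $\Gamma=\{\nu_3=0\}\cap\mathcal Z$ is a graph $x'=\gamma(x_3)$ with $|\gamma|+|\gamma'|\le\eta$, and $\nu_3$ changes sign across it. There is a height-preserving diffeomorphism $S$ of $\mathcal Z$ taking $\Gamma$ to the $x_3$-axis, with $|DS-\mathrm{Id}|\le\eta$ and $S=\mathrm{id}$ for $|x'|\ge1/2$.*

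**(b)** *There is an immersion $X(r,t)=S^{-1}(re^{it},u(r,t))$ of a rectangle $[-1,1]\times I$ into $D$, with $u(0,I)=[-1,1]$. The pitch $\varepsilon(t)=u_t(0,t)$ satisfies $0<\varepsilon\le\eta$ and $\varepsilon\,|A|(X(0,t))\le2$. Moreover,*
$$|\varepsilon'|\le\eta\varepsilon,\qquad|u_r|\le\eta,\qquad|u_t-\varepsilon|\le\eta(|r|+\varepsilon).$$

**(c)** $0<u(-r,t+\pi)-u(r,t)\le\varepsilon(t)^{1/2}$.

**(d)** *There is a smooth function $T$ on $\mathcal Z$ with minimal level sets and $|\nabla T-e_3|\le\eta$. The field $N=\nabla T/|\nabla T|$ satisfies $|\nabla N|\le\eta$.*

**(e)** *There is a function $F$ on $I$ whose derivative $m$ satisfies $0<m\le\varepsilon^{1/2}$, and $m(t')\le2m(t)$ for $|t-t'|\le1$. The functions $k_\pm(t)=T(X(\pm1,t))-F(t)$ satisfy $|k_\pm|+|k_\pm'|\le Cm$.*

Steps 1–3 below follow the ideas of Meeks [7]; compare also [9]. Step 5 is a form of Colding and Minicozzi's sublinear growth of the separation between sheets.

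**Proof.** It suffices to take disks $D_n$ satisfying the hypotheses with $\Lambda=n$, and to verify the conclusions along a subsequence. By (F1), we may assume that the $D_n$ converge to the horizontal foliation, with the $x_3$-axis as singular line. Estimates below are proved along arbitrary bounded sequences of points, so they hold uniformly on bounded sets.

*Step 1: all blow-ups are vertical.* Let $y_n\in D_n$ be bounded, with $\rho_n\le1$ and $\rho_n|A|(y_n)\ge1$. We claim that every limit of $(D_n-y_n)/\rho_n$ is a vertical helicoid or the horizontal foliation.

Apply (F2) at $y_n$. The resulting graph contains points in a fixed compact set away from the $x_3$-axis, where its tangent planes become horizontal. So its normal is everywhere within $C\delta$ of vertical. In the dilated limit, the same graph contains points arbitrarily far from the limiting axis. At such points the normal is arbitrarily close to the direction of that axis. Since $\delta$ is arbitrary, the claim follows.

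*Step 2: tilted points are helicoidal.* Let $y_n\in D_n$ be bounded, with $\limsup|\nu_3(y_n)|<1$. We claim that $|A|(y_n)\to\infty$, and that $|A|(y_n)(D_n-y_n)$ subconverges to a vertical helicoid.

The points $y_n$ approach the $x_3$-axis. Let $\rho_n$ be the least $\rho$ with $\rho\max_{\bar B_\rho(y_n)}|A|\ge1$. Then $\rho_n\to0$. The disks $(D_n-y_n)/\rho_n$ have bounded curvature in $B_{1/2}$ and a nonhorizontal limiting tangent plane at $0$. So they cannot converge to the horizontal foliation. Step 1, applied at a point where the maximum is attained, proves the claim.

*Step 3: the axis.* On a vertical helicoid, $\nu_3$ vanishes exactly on the axis, and does so transversally. By Step 2, in any fixed cylinder the set $\{\nu_3=0\}$ consists of curves converging in $C^1$ to the $x_3$-axis. It is nonempty by Lemma 3.

Suppose it had two points at the same height, at distance $\rho_n$. By Step 2 and multiplicity one, $\rho_n|A|\to\infty$ at both points. Dilation by $1/\rho_n$ would then give two blow-up points at the same height, contradicting Step 1. So there is exactly one curve, $x'=\gamma(x_3)$.

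Fix a cutoff $\psi$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. The map $S(x)=(x'-\psi(|x'|)\gamma(x_3),x_3)$ satisfies (a). In the blow-ups of Step 2, $\gamma$ converges smoothly to a constant. Hence the corresponding blow-ups of $S(D_n)$ also converge smoothly to vertical helicoids.

*Step 4: polar coordinates.* Let $\mathcal M$ be the closure of
$$\{(r,t,z):r\ne0,\ (re^{it},z)\in S(D_n)\}.$$
We claim that $\mathcal M$ is locally a smooth graph $z=u(r,t)$ with $u_r=o(1)$. Along sequences where $|\nu_3|\to1$, this is immediate. Along other sequences, use Step 2. Locally the dilated surface is $\{g=0\}$, where $g$ vanishes on the axis and converges smoothly to $\operatorname{Im}(x'e^{-i(kz+t_0)})$ for some $k\ne0$. Then $g(re^{it},z)/r$ converges smoothly to $\sin(t-kz-t_0)$, including at $r=0$. The implicit function theorem proves the claim.

Choose a branch $u(0,t)$ and continue it in $r$. Continuation is possible because $\mathcal M$ is closed and $u_r$ is small. After a reflection, $\varepsilon=u_t(0,\cdot)>0$. Step 2 gives $\varepsilon\to0$ and $\varepsilon|A|\to\sqrt2$ on the axis. It also gives
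$$\frac{u(\varepsilon(t_n)r,\ t_n+t)-u(0,t_n)}{\varepsilon(t_n)}\longrightarrow t\qquad\text{smoothly on compact sets.} \tag{5}$$
In particular, $\varepsilon'=o(\varepsilon)$.

The function $u(-r,t+\pi)$ is another branch of $\mathcal M$, and it exceeds $u$ at $r=0$. Distinct branches cannot meet, so
$$u(r,t)<u(-r,t+\pi)<u(r,t+2\pi). \tag{6}$$

*Step 5: separation.* Put $W(r,t)=u(r,t+2\pi)-u(r,t)$. We treat $r>0$; the case $r<0$ is identical. Suppose $r_n\le1$ and $r_n/\varepsilon(t_n)\to\infty$, and dilate by $1/r_n$ about $X(0,t_n)$. By Step 1, the limit is the horizontal foliation. The dilated maps $X(r_nr,t_n+t)$ converge to $(re^{it},0)$. For $r>0$, they therefore describe multivalued minimal graphs with gradient tending to zero. Hence $u_t(r_n,t_n)=o(r_n)$. Together with (5), this proves (b).

Since $DS\to\mathrm{Id}$, the vertical separation between consecutive sheets of these graphs is $(1+o(1))W/r_n$. This separation is positive and solves a linear elliptic equation that converges to Laplace's equation. By Harnack's inequality, after normalization it subconverges to a positive harmonic function on the universal cover of $\mathbb C\setminus\{0\}$. Such a function is constant. Thus
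$$W(r_nr,t_n+t)/W(r_n,t_n)\to1\qquad\text{locally uniformly on }\{r>0\}. \tag{7}$$

So there is $\Lambda_1$ such that, for large $n$, we have $W(r,t)\le2^{1/4}W(r/2,t)$ whenever $\Lambda_1\varepsilon(t)\le r\le1$. For $r\le\Lambda_1\varepsilon(t)$, (5) gives $W\le7\varepsilon$. Iterating yields $W\le C\varepsilon^{3/4}\le\varepsilon^{1/2}$. With (6), this proves (c).

*Step 6: the foliation.* Let $f_+(\theta)=u(1,\theta)$, $f_-(\theta)=u(-1,\theta+\pi)$ and $W_1(t)=W(1,t)$. Near $|x'|=1$, the map $S$ is the identity. By interior estimates, (6) and (7), the following hold on bounded intervals of $\theta-t$:

- $f_+(\theta)-f_+(t)\to0$ smoothly;
- $W_1(\theta)/W_1(t)\to1$ smoothly;
- $\|f_--f_+\|_{C^1}\le CW_1(t)$.

Fix $0\le\beta\in C_c^\infty(\mathbb R)$ with $\sum_j\beta(\theta+2\pi j)=1/(2\pi)$, and let $\chi=\beta*\mathbf 1_{[-\pi,\pi]}$. The $2\pi$-translates of $\chi$ sum to $1$. With $\theta_j=\theta+2\pi j$, define the periodic function
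$$\phi_t(\theta)=\sum_j\chi(\theta_j-t)f_+(\theta_j).$$
Summation by parts gives
$$\partial_t\phi_t(\theta)=\sum_j\beta(\theta_j-t+\pi)W_1(\theta_j).$$
So $\phi_t-f_+(t)\to0$ and $2\pi\,\partial_t\phi_t/W_1(t)\to1$, both in $C^3$.

Let $U_t$ solve the minimal surface equation on the unit disk with boundary values $\phi_t$. Schauder estimates for the equation and its linearization give
$$U_t-f_+(t)\to0,\qquad2\pi\,\partial_tU_t/W_1(t)\to1\qquad\text{in }C^2\text{ up to the boundary.}$$
As $u(0,t)$ ranges over $[-3,3]$, these graphs foliate a region containing $\mathcal Z$. Define $F(t)=U_t(0)$ and $T(x',U_t(x'))=F(t)$. Then $\nabla T\to e_3$, and
$$|\nabla N|\le C\big(|\nabla^2U_t|+|\nabla\partial_tU_t|/\partial_tU_t\big)\to0 .$$
This proves (d). The assertions about $m$ hold because $m=(1+o(1))W_1/(2\pi)$.

Finally, $\|f_\pm-\phi_t\|_{C^1}\le CW_1(t)$ on $|\theta-t|\le2\pi$. For such $\theta$, the point $(e^{i\theta},f_\pm(\theta))$ therefore lies on a leaf with parameter $t'$, where $|t'-t|\le C$. The derivative of $T$ along the curve at that point is $\partial_3T\cdot(f_\pm'-\phi_{t'}')=O(W_1(t))$. These two facts give the bounds on $k_\pm$. ∎

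## 6. Proof of Theorem A

Fix a small absolute constant $\eta$, and place the given point of $K$ at the origin. By the convex hull property, the components of $D_n$ in a small generic closed ball are disks. By (F3), for large $n$ only one of them comes near $0$. After a fixed dilation, Proposition 4 applies to that component for all large $n$.

Passing to a subsequence only enlarges $K$. So we may assume that the orthogonal transformations converge, and work in the transformed coordinates. We may also assume that the curves $\Gamma$ converge uniformly, and that the fields $N$ converge uniformly to a Lipschitz field $N_\infty$.

We shall prove that, for $p,q\in K\cap B_{1/2}$ with $0<d=|p-q|\le1/100$,
$$|(q-p)\times N_\infty(p)|\le C\,d\,\omega(d). \tag{8}$$
Below, $o(1)$ refers to $n\to\infty$ with $p,q$ fixed. We pass to further subsequences freely.

By Lemma 3, there are $t_1,t_2$, depending on $n$, with $X(0,t_1)\to p$, $X(0,t_2)\to q$ and $\varepsilon(t_i)\to0$. Since $N_\infty$ is Lipschitz, we may assume $t_1<t_2$. For large $n$,
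$$d/2\le\int_{t_1}^{t_2}\varepsilon\le2d .$$
The bound $|\varepsilon'|\le\eta\varepsilon$ then shows that $t_2-t_1\to\infty$, and that $\varepsilon\le d$ on $[t_1,t_2]$.

Let $\Sigma=X([-1,1]\times[t_1,t_2])$. We call the two curves $t=t_i$ the *cuts*. Each has length at most $3$. Write $N^\top$ for the part of $N$ tangent to $\Sigma$.

### Step 1: the cuts become tangent to leaves

We claim that, on the cut $t=t_i$,
$$T-F(t_i)\to0\ \text{ uniformly},\qquad N^\top\to0\ \text{ for each }0<|r|<1. \tag{9}$$

By (b), the functions $u(r,t_i+t)$ subconverge locally uniformly. By (b) and (c), the limit is a $2\eta$-Lipschitz function of $re^{it}$ alone. The maps $S$ also subconverge. Thus $X(r,t_i+t)$ converges onto a single Lipschitz graph over the closed unit disk.

For $0<|r|<1$, the approximating surfaces are locally minimal graphs of bounded slope, so the convergence there is smooth. The limit is therefore minimal away from one point, and an isolated singularity of a minimal graph is removable.

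By (e), the leaves $\{T=F(t_i)\}$ have the same limiting boundary values as this graph. By the maximum principle, they converge to it uniformly, and hence smoothly in the interior. Since $T$ and $N$ are uniformly Lipschitz, (9) follows.

In particular, $\int_{t_1}^{t_2}m\le2d$ for large $n$. By (e), $m\le4d$ on $[t_1,t_2]$.

### Step 2: a comparison function with small energy

Extend $F|_{[t_1,t_2]}$ by constants to a continuous function $\hat F$ on $\mathbb R$. Put
$$\mathcal F(s,t)=\frac12\int_{-1}^1\hat F(t+s\xi)\,d\xi,\qquad M(s,t)=\frac1{2s}\int_{t-s}^{t+s}\hat F'.$$
Then
$$|\mathcal F_s|,\ |\mathcal F_t|\le M,\qquad M\le\frac{Cd}{1+s},\qquad\int_{\mathbb R}M(s,t)\,dt\le2d. \tag{10}$$
Let $\ell=\log(1/d)$, and define a Lipschitz function on $\Sigma$ by
$$\tilde T=\mathcal F\big(\min\{\log(1/|r|),\ell\},\,t\big)+(2|r|-1)_+\,k_{\operatorname{sgn}r}(t).$$
Then $\tilde T=T$ for $|r|=1$. On the cuts, $\tilde T-T\to0$ uniformly. This follows from (9), because $m\to0$ within the fixed distance $\ell$ of $t_i$.

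We claim that
$$\int_\Sigma|\nabla^\Sigma\tilde T|^2\le C\,d\,\omega(d). \tag{11}$$
By (b), the metric of $\Sigma$ is uniformly equivalent to $dr^2+(|r|+\varepsilon)^2dt^2$. The term involving $k_\pm$ has energy at most $C\int m^2\le Cd^2$.

On $\{|r|\ge d\}$, substitute $s=\log(1/|r|)$. By (10), the energy of the first term there is at most
$$C\int_0^\ell\!\!\int M^2\,dt\,ds\le Cd^2\log(1+\ell)\le C\,d\,\omega(d).$$

On $\{|r|\le d\}$, its energy is at most
$$C\int_{t_1}^{t_2}\lambda(t)M(\ell,t)^2\,dt,\qquad\text{where }\lambda=\log(1/\varepsilon)\ge\ell .$$
By (10), it suffices to show that $\lambda M(\ell,\cdot)\le Cd$. Where $\lambda\le8\ell$, this also follows from (10). In general, $|\lambda'|\le\eta$ and $m\le e^{-\lambda/2}$ give $M(\ell,t)\le e^{-\lambda(t)/4}$. So where $\lambda>8\ell$, we have $\lambda M\le Ce^{-\lambda/8}\le Cd$. This proves (11).

### Step 3: the tilt estimate

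The surface $\Sigma$ is minimal, and $\operatorname{div}N=0$ because the leaves are minimal. So
$$\operatorname{div}_\Sigma N^\top=-\langle\nabla_\nu N,\nu\rangle .$$
As $\nabla_\nu N\perp N$, this has absolute value at most $\eta|N^\top|$.

Let $\varphi=T-\tilde T$, and let $\|\cdot\|$ be the norm of $L^2(\Sigma)$. Integrate $\operatorname{div}_\Sigma(\varphi^2x)$ and $\operatorname{div}_\Sigma(\varphi N^\top)$ over $\Sigma$. The boundary terms are $o(1)$, and $|x|\le3$. We obtain
$$\|\varphi\|\le3\|\nabla^\Sigma\varphi\|+o(1),$$
$$\tfrac12\|\nabla^\Sigma T\|^2\le2\|\nabla^\Sigma T\|\big(\|\nabla^\Sigma\tilde T\|+\eta\|\varphi\|\big)+o(1).$$
For small $\eta$, these inequalities and (11) give
$$\int_\Sigma|N^\top|^2\le C\,d\,\omega(d)+o(1). \tag{12}$$

### Step 4: balancing

Let $\Sigma^\pm=\Sigma\cap\{\pm r\ge0\}$ and $\Gamma_0=\Sigma\cap\{r=0\}$. Orient each half by its upward normal $\nu^\pm$. By (a), $\nu^+=-\nu^-$ along $\Gamma_0$. The two halves therefore induce the *same* orientation on $\Gamma_0$.

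Put $\xi=\nu^\pm-N$. Since $\nu_3^\pm\ge0$ and $N$ is close to $e_3$, we have $|\xi|\le C|N^\top|$.

For a constant unit vector $e$, let $Y=\psi(|x'|)\,N\times e$. Then $Y\perp N$ and $|Y|+|\nabla Y|\le C$. Since $\operatorname{div}N=0$,
$$\operatorname{curl}(N\times Y)=N\operatorname{div}Y+\nabla_YN-\nabla_NY .$$
Using $\xi\cdot N=-|\xi|^2/2$, and differentiating $Y\cdot N=0$, we find
$$\mathcal E:=\operatorname{div}_\Sigma Y-\nu^\pm\cdot\operatorname{curl}(N\times Y)=\tfrac12|\xi|^2\operatorname{div}Y-\langle\nabla_\xi Y,\xi\rangle+\langle\nabla_\xi N,Y\rangle-\langle\nabla_YN,\xi\rangle .$$
The second fundamental form of the leaves is symmetric, so the last two terms together equal $(\xi\cdot N)\langle\nabla_NN,Y\rangle$. Hence
$$|\mathcal E|\le C|\xi|^2\le C|N^\top|^2 .$$

Let $\mathbf t$ be the oriented unit tangent of the boundary. The first-variation formula and Stokes' theorem give
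$$\int_{\Sigma^\pm}\mathcal E=\int_{\partial\Sigma^\pm}\mathbf t\cdot\big((\nu^\pm-N)\times Y\big).$$
Add these two identities. The curves $|r|=1$ contribute nothing, and the cuts contribute $o(1)$ by (9). Along $\Gamma_0$, the terms containing $\nu^\pm$ cancel. What remains is
$$-2\int_{\Gamma_0}\mathbf t\cdot\big(N\times(N\times e)\big)=2e\cdot\int_{\Gamma_0}\big(\mathbf t-(\mathbf t\cdot N)N\big).$$
Since $e$ is arbitrary, (12) yields
$$\Big|\int_{\Gamma_0}\big(\mathbf t-(\mathbf t\cdot N)N\big)\Big|\le C\,d\,\omega(d)+o(1).$$
The arc $\Gamma_0$ has length at most $2d$, and $|N-N_\infty(p)|\le d+o(1)$ along it. Also $\int_{\Gamma_0}\mathbf t=\pm(q-p)+o(1)$. This proves (8).

### Step 5: extension to a curve

By Lemma 3 and (a), $K\cap\bar B_{1/4}$ is the graph of a Lipschitz function $f$ over a compact set $E\subset\mathbb R$. Write $N_\infty(f(t),t)$ as a multiple of $(f_1(t),1)$. Then $f_1$ is Lipschitz on $E$. By (8), for nearby $s,t\in E$,
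$$|f(s)-f(t)-f_1(t)(s-t)|\le C|s-t|\,\omega(|s-t|).$$
The modulus $\omega$ is increasing and concave. Under these conditions, the Whitney–Glaeser extension theorem [3] extends $f$ to a $C^1$ function on $\mathbb R$ whose derivative equals $f_1$ on $E$ and has modulus of continuity $C\omega$. Undoing the dilation changes only the constant. This proves Theorem A. ∎
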